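\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cB{\mathcal B}
\def\cN{\mathcal N}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Conformal dimension of planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the range of planar Brownian motion almost surely has conformal dimension $2$. That is, ${\rm dim}_H^\rho(B([0,1]))\geq 2$ for every metric $\rho$ on the range that is quasisymmetric to the Euclidean one, even if $\rho$ depends on the path. The same holds for the set of points of any given finite multiplicity and for the first passage sets of the Gaussian free field. As in the proof of the KPZ formula by Rhodes and Vargas, a Frostman measure is built from fractional powers of the multiplicative weights of the metric. Planar duality takes the place of the independence between the set and the metric.
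\end{abstract}

{\footnotesize\noindent{\bf Key words or phrases:} Conformal dimension, Hausdorff dimensions, Planar Brownian motion, Multiplicative cascades.}

\section{Introduction}

The conformal dimension of a metric space is the infimum of the Hausdorff dimensions of its quasisymmetric images. It goes back to Pansu's work \cite{Pa} on boundaries of negatively curved spaces (see \cite{MT} for a survey), and its study for random sets is recent. Rossi and Suomala \cite{RS} proved that the dimension of fractal percolation can be lowered. Anttila, Eriksson-Bique and Py\"or\"al\"a \cite{AEP} obtained results in the opposite direction for variants of this model whose parameters degenerate at small scales. Binder, Hakobyan and Li \cite{BHL} proved that the graph of linear Brownian motion has conformal dimension $3/2$, and Miller and Yuan \cite{MY} that the Brownian sphere has conformal dimension $2$.

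For the range of planar Brownian motion, we know of no earlier bounds other than the trivial ones, $1$ and $2$. Quasiconformal maps of the whole plane preserve the class of sets of dimension $2$ \cite{GV}, but a quasisymmetric metric on the range need not come from such a map. Moreover the range has zero area and has cut points \cite{Bu}, and it lacks the product-like structure of the graph that is used in \cite{BHL}.

We show here that the conformal dimension of the range is $2$. Our argument resembles in part the proof of the KPZ formula by Rhodes and Vargas \cite{RV}, which builds on that of Benjamini and Schramm \cite{BS}. To bound from below the dimension of a set in a metric defined by multiplicative weights, they put on the set a measure defined by the $q$-th powers of these weights, and scale invariance reduces the problem to an estimate at a single scale. A quasisymmetric metric also has multiplicative weights, namely the ratios of the diameters of nested discs. But they may now be chosen after seeing the path, so as to push the mass towards places that the path is about to miss. We therefore multiply the $q$-th powers by the exponential of a second field, which records how the number of Brownian excursions changes from one scale to the next. The single scale estimate becomes a lower bound on the effective conductance of a random network, which does not involve the metric. It follows from planar duality, because the field is almost symmetric in law.

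Sections 2 and 3 collect the background on excursions, networks and conformal dimension. The main result, Theorem \ref{main}, is stated in Section 4, and its consequences for multiple points and for the Gaussian free field in Section 5. The proofs are in Sections 6 and 7.

\begin{remark}
Several ingredients are borrowed. Splitting mass according to powers of diameters was used for deterministic Cantor sets by Hakobyan \cite{Ha}. Counting excursions across nested annuli is the method of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}. The duality for planar conductivities is classical \cite{Ke}, and Biskup, Ding and Goswami \cite{BDG} combined it with the symmetry $h\mapsto -h$ of the Gaussian free field. We obtain an approximate symmetry by Lindeberg's replacement method (see \cite{Ch}).
\end{remark}

\section{Introductory background about excursions and networks}

The facts in this section are classical: see \cite{MP,RY} for Brownian motion and \cite{LP} for networks. We identify $\R^2$ with $\C$, write $D(x,r)$ for a closed disc and set $\D=D(0,1)$.

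\vspace{2mm}
{\bf Brownian excursions.} Let $R>4$.

\begin{definition}{\bf Standard excursion.}
A standard excursion is a planar Brownian motion started at a uniform point of $\partial\D$ and stopped on $\partial D(0,R)$. We denote by $\mu_R$ the law of the intersection of its range with $\D$, which is a nonempty compact set.
\end{definition}

\begin{definition}\label{visits}{\bf Visits, pieces and skeleton.}
Let $D(y,Rr)$, $y\in Y$, be finitely many disjoint discs. Consider a Brownian motion started outside them and stopped on a circle that surrounds them all. A visit to $y$ starts when the path hits $\partial D(y,Rr/2)$ while no visit is in progress, and it ends at the next hitting time of $\partial D(y,Rr)$. The visit is successful if its range $A$ meets $D(y,r)$, and its piece is then $r^{-1}(A-y)\cap\D$. The skeleton of the path is the list of the starting points, end points and success indicators of its visits.
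\end{definition}

\begin{proposition}\label{BM}{\bf Classical properties.}
\begin{enumerate}
\item A planar Brownian motion started at distance $r\in\,]r_1,r_2[$ from a point reaches distance $r_2$ before distance $r_1$ with probability $\ln(r/r_1)/\ln(r_2/r_1)$.
\item The mean time spent by a standard excursion in a Borel set $A\subset\D$ is $\pi^{-1}|A|\ln R$, where $|A|$ is the area of $A$.
\item Given the skeleton, the visits are independent. Each of them is a Brownian motion stopped on $\partial D(y,Rr)$ and conditioned on its own three entries of the skeleton.
\item Up to a time change, a planar Brownian motion started away from $0$ equals $e^{U+i\Theta}$, where $U$ and $\Theta$ are independent linear Brownian motions.
\item Stop a linear Brownian motion started at $0$ when it hits $\ell>0$. The parts before and after its last zero are independent. The second one is a three dimensional Bessel process stopped at $\ell$, and its duration $T$ satisfies $\E[e^{-T/2}]=\ell/\sinh\ell$.
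\end{enumerate}
\end{proposition}

{\bf A self-dual network.} Let $L\geq2$ be even and $\delta=1/(4L)$. The vertices of the network are the points $\delta(j,k)$ with $j$ even, $k$ odd, $|j|\leq L$ and $|k|<L$. Its left and right sides are $\{j=-L\}$ and $\{j=L\}$. Two vertices at distance $2\delta$ are joined by a bond, unless they belong to the same side. We identify a bond $b$ with its midpoint and write $b^-,b^+$ for its ends. The set of bonds is thus
$$\cB=\{\delta(j,k);\ j\equiv k \bmod 2,\ |j|<L,\ |k|<L\}.$$
It has at most $4L^2$ elements and is invariant under the quarter turn $b\mapsto b^\perp$ about $0$. For $h\in\R^{\cB}$ we set $h^\perp_b=h_{b^\perp}$.

\begin{definition}{\bf Logarithmic conductance.}
For $h\in\R^\cB$, let
$$F(h)=\ln\,\min_f\sum_{b\in\cB}e^{h_b}\big(f(b^+)-f(b^-)\big)^2,$$
where $f$ runs over the functions on the vertices that equal $0$ on the left side and $1$ on the right side.
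\end{definition}

\begin{proposition}\label{net}{\bf Properties of $F$.}
\begin{enumerate}
\item $F$ is nondecreasing in each coordinate, and $F(h+t)=F(h)+t$ for constant $t$.
\item $F(-h)=-F(h^\perp)$.
\end{enumerate}
\end{proposition}

The second item is planar duality. The dual network, with the reciprocal conductances, has the reciprocal effective conductance, and here the dual network is the original one turned by a right angle.

\section{Conformal dimension}

We write ${\rm dim}_H^\rho$ and $\diam_\rho$ for the Hausdorff dimension and the diameter in a metric $\rho$. The letter $\rho$ is omitted for the Euclidean metric.

\begin{definition}
A metric $\rho$ on $X\subset\C$ is quasisymmetric if there is an increasing homeomorphism $\eta$ of $[0,\infty[$ such that, for all $x,y,z\in X$ with $x\neq z$,
$$\frac{\rho(x,y)}{\rho(x,z)}\leq\eta\Big(\frac{|x-y|}{|x-z|}\Big).$$
The conformal dimension ${\rm dim}_C(X)$ is the infimum of ${\rm dim}_H^\rho(X)$ over these metrics.
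\end{definition}

Clearly ${\rm dim}_C(X')\leq{\rm dim}_C(X)\leq2$ if $X'\subset X\subset\C$. The next lemma comes from \cite{TV}; it is also the combination of Proposition 10.8 and Theorem 11.3 of \cite{He}.

\begin{lemma}\label{TV}{\bf (Tukia--V\"ais\"al\"a)}
Let $\rho$ be a quasisymmetric metric on a compact connected set $X$. There are $A\geq1$ and $\alpha\in\,]0,1]$ such that, whenever $S\subset T\subset X$ and $\diam S>0$,
$$A^{-1}\Big(\frac{\diam S}{\diam T}\Big)^{1/\alpha}\leq\frac{\diam_\rho S}{\diam_\rho T}\leq A\Big(\frac{\diam S}{\diam T}\Big)^{\alpha}.$$
\end{lemma}

We also use the easy half of Frostman's lemma (see \cite{MP}).

\begin{lemma}\label{frost}{\bf (Frostman)}
If a metric space $(K,\rho)$ carries a Borel probability measure $\nu$ such that $\nu(S)\leq C(\diam_\rho S)^q$ for all closed sets $S$, then ${\rm dim}_H^\rho(K)\geq q$.
\end{lemma}

\section{Conformal dimension of the Brownian range}

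Let $B$ be a planar Brownian motion started at $0$. By an interval we mean a compact subinterval of $[0,\infty[$ of positive length. For an interval $I$ and an integer $p\geq1$, let $M_p(I)$ be the set of points that $B$ visits at $p$ or more distinct times of $I$. In particular $M_1(I)=B(I)$.

\begin{theorem}\label{main}
Almost surely, for every interval $I$, every $p\geq1$ and every quasisymmetric metric $\rho$ on $B(I)$,
$${\rm dim}_H^\rho\big(M_p(I)\big)\geq2.$$
In particular, almost surely, ${\rm dim}_C(B(I))=2$ for every interval $I$.
\end{theorem}

\begin{remark}
The exceptional event does not depend on $\rho$. Hence, almost surely, no quasisymmetric embedding of $B([0,1])$ into any metric space lowers its Hausdorff dimension.
\end{remark}

\section{Multiple points and the Gaussian free field}

{\bf Multiple points.} In Theorem \ref{main} the metric is defined on the whole range. It is enough that it be defined on the multiple points.

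\begin{theorem}\label{mult}
Almost surely, ${\rm dim}_C(M_p(I))=2$ for every $p\geq1$ and every interval $I$.
\end{theorem}

{\bf First passage sets.} Consider a Gaussian free field in the unit disc with zero boundary values, and let $a>0$. Informally, its first passage set $\mathbb A_{-a}$ consists of the points joined to the boundary by a path along which the field stays above $-a$. We refer to \cite{ALS} for the definition.

\begin{theorem}\label{GFF}
For each $a>0$, almost surely ${\rm dim}_C(\mathbb A_{-a})=2$.
\end{theorem}

\section{Proof of Theorem \ref{main}}

The construction depends on a large integer $n$. We set
$$L=2^n,\qquad \delta=\frac1{4L},\qquad m=n^{13},\qquad R=m^3,\qquad \lambda=\frac{\delta}{4n^3R}.$$
The cell of a bond $b\in\cB$ is the square of side $\delta$ centred at $b$, with sides parallel to the axes. Cells have disjoint interiors and lie in $D(0,1/2)$. Cut the cell of $b$ into $n^6$ equal squares, let $Y_b$ be the set of their centres, and put $Y=\bigcup_bY_b$. Distinct points of $Y$ are at distance at least $\delta/n^3=4R\lambda$. So the discs $D(y,R\lambda)$, $y\in Y$, are disjoint, and each lies in its cell. For large $n$,
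\begin{equation}\label{sizes}
\delta/\lambda=4n^{42},\qquad 2^n\leq1/\lambda\leq 2R/\lambda\leq e^n,\qquad \#Y\leq e^{2n}.
\end{equation}
The letters $c,C$ denote positive constants that do not depend on $n$.

\begin{definition}
An $n$-tree is a rooted tree in which every node $u$ carries a disc $D_u=D(x_u,r_u)$ and a real number $V_u$, with the following properties. The family $(V_u)$ is bounded. The disc of each child of $u$ is $D(x_u+r_uy,\lambda r_u)$ for some $y\in Y$. Every node $u$ is of one of two types.
\begin{itemize}
\item Spreading: $u$ has exactly one child $u_b$ for each $b\in\cB$, this child corresponds to a point $y\in Y_b$, and
$$F\big((V_{u_b}-V_u)_{b\in\cB}\big)\geq-3.$$
\item Climbing: $u$ has a single child $u'$, and $V_{u'}-V_u\geq n^{3/2}$.
\end{itemize}
The limit set of the tree is $\bigcap_k\bigcup_{|u|=k}D_u$, where $|u|$ is the generation of $u$.
\end{definition}

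The theorem follows from two propositions, the first of which is deterministic.

\begin{proposition}\label{det}
Let $\rho$ be a quasisymmetric metric on a compact connected set $X\subset\C$, and let $0<q<2$. For all large $n$, the following holds. If an $n$-tree has limit set $K\subset X$ and root radius at most $\frac12\diam X$, then ${\rm dim}_H^\rho(K)\geq q$.
\end{proposition}

\begin{proposition}\label{prob}
Let $p\geq1$ and let $n$ be larger than a constant depending only on $p$. Almost surely, for every $t>0$, there is an $n$-tree with limit set contained in $M_p([0,t])$ and root radius at most $\frac12\diam B([0,t])$.
\end{proposition}

Indeed, almost surely the conclusion of Proposition \ref{prob} holds for all $p$, all large $n$ and all the motions $B(s+\cdot)-B(s)$ with $s\geq0$ rational. On this event, let $I,p,\rho$ and $q<2$ be given. Proposition \ref{det}, with $X=B(I)$ and $n$ large, gives ${\rm dim}_H^\rho(M_p(I))\geq q$. Letting $q\to2$ proves Theorem \ref{main}.

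\vspace{2mm}
\noindent{\bf Proof of Proposition \ref{det}.} Let $A,\alpha$ be given by Lemma \ref{TV}. In this proof $c$ and $C$ depend only on $A,\alpha,q$. For a node $u$, put
$$\Delta_u=X\cap D(x_u,2r_u),\qquad \rho_u=\diam_\rho\Delta_u,\qquad w_u=\rho_u^q\,e^{V_u}.$$
The disc $D_u$ contains a point of $K$. Since $X$ is connected and $\diam X\geq2r_u$, some point of $X$ is at distance exactly $r_u$ from it. Hence $r_u\leq\diam\Delta_u\leq4r_u$. If $u'$ is a child of $u$, then $\Delta_{u'}\subset\Delta_u$, and Lemma \ref{TV} gives
\begin{equation}\label{ratio}
c\lambda^{1/\alpha}\leq\rho_{u'}/\rho_u\leq C\lambda^\alpha.
\end{equation}
We claim that, for large $n$ and every node $u$,
\begin{equation}\label{super}
\sum_{u'\text{ child of }u}w_{u'}\geq w_u.
\end{equation}
If $u$ is climbing, then $w_{u'}/w_u\geq c\exp(n^{3/2}-qn/\alpha)\geq1$ by \eqref{sizes} and \eqref{ratio}.

Suppose that $u$ is spreading. After a similarity, we may assume $D_u=\D$. For each vertex $v$ of the network, choose a bond $b$ with an end at $v$ and a point $z_v\in X\cap D_{u_b}$. Then $z_v\in\Delta_u$ and $|z_v-v|\leq2\delta$. Define
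$$f(v)=\min\{\rho(z_v,z_{v'});\ v'\text{ on the left side}\}.$$
This function vanishes on the left side. If $v$ is on the right side and $v'$ on the left side, then $|z_v-z_{v'}|\geq1/2-4\delta\geq1/4$. Lemma \ref{TV}, applied to $\{z_v,z_{v'}\}\subset\Delta_u$, shows that $f\geq c\rho_u$ on the right side.

For a bond $b$, the set $T=X\cap D(b,3\delta)$ contains $z_{b^-}$, $z_{b^+}$ and $\Delta_{u_b}$. Lemma \ref{TV}, applied to $\Delta_{u_b}\subset T$, gives
$$|f(b^+)-f(b^-)|\leq\rho(z_{b^+},z_{b^-})\leq\diam_\rho T\leq C(\delta/\lambda)^{1/\alpha}\rho_{u_b}.$$
We use $\min(1,f/(c\rho_u))$ as a test function in the definition of $F$, and then the upper bound in \eqref{ratio}:
\begin{align*}
e^{-3}&\leq C(\delta/\lambda)^{2/\alpha}\sum_be^{V_{u_b}-V_u}(\rho_{u_b}/\rho_u)^2\\
&\leq C(\delta/\lambda)^{2/\alpha}\lambda^{\alpha(2-q)}\sum_bw_{u_b}/w_u.
\end{align*}
By \eqref{sizes}, the factor in front of the last sum tends to $0$ as $n\to\infty$. This proves \eqref{super}.

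Give mass $1$ to the root $o$, and share the mass of each node among its children in proportion to their weights $w$. This defines a probability measure $\nu$ on $K$. By \eqref{super} and induction on the generation,
$$\nu(D_u)\leq w_u/w_o\leq C'\rho_u^q,$$
where $C'$ depends on the tree and is finite because $(V_u)$ is bounded. Since $\rho_u\to0$ as $|u|\to\infty$, the measure $\nu$ has no atoms.

Let $S\subset K$ be closed with $\diam S>0$, and put $r_k=\lambda^kr_o$. Distinct discs of generation $k$ are at distance more than $r_k$. So if $r_{k+1}<\diam S\leq r_k$, then $S$ lies in a single disc $D_u$ of generation $k$. If $\diam S>r_0$, take $u=o$. In both cases $S\subset\Delta_u$ and $\diam S\geq\frac\lambda4\diam\Delta_u$. Lemma \ref{TV} yields
$$\nu(S)\leq C'\rho_u^q\leq CC'\lambda^{-q/\alpha}(\diam_\rho S)^q,$$
and Lemma \ref{frost} applies.\qed

\vspace{2mm}
\noindent{\bf Proof of Proposition \ref{prob}.} From now on, constants and the meaning of ``large $n$'' depend only on $p$. For $x\in\R^p$, let
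$$V(x)=-\frac{n^2}{m^3}\sum_{i=1}^p(2m^2-x_i)_+^2.$$
We call labels the elements of the finite set
$$\cN=\{N\in\{0,\dots,2m^2\}^p;\ V(N)\geq-n^2m\}.$$
Every label satisfies $m^2\leq N_i\leq2m^2$ for all $i$. The coordinate $N_i$ will be a number of excursions of colour $i$. A \emph{pattern} for a label $N$ is a family of pairs in $Y\times\cN$ of one of two forms:
\begin{itemize}
\item a family $(y_b,N^b)_{b\in\cB}$ with $y_b\in Y_b$ and $F\big((V(N^b)-V(N))_b\big)\geq-3$;
\item a single pair $(y,N')$ with $V(N')-V(N)\geq n^{3/2}$.
\end{itemize}

Let $Z=(Z_1,\dots,Z_p)$ be a tuple of compact subsets of $\C$. We say that $Z$ is $(0,N)$-good if every $Z_i$ meets $\D$. We say that it is $(k+1,N)$-good if there is a pattern for $N$ such that $\lambda^{-1}(Z-y)$ is $(k,N')$-good for every pair $(y,N')$ of this pattern.

Being $(k,N)$-good is measurable, since it only depends on which of finitely many discs are met by each $Z_i$. It is preserved when the $Z_i$ are enlarged. By induction, a $(k+1,N)$-good tuple is $(k,N)$-good. Call $Z$ $N$-good if it is $(k,N)$-good for all $k$. As there are finitely many patterns, a single pattern then works for all $k$. Iterating this observation, we obtain an $n$-tree with root disc $\D$, where $V_u$ is the value of $V$ at the label of $u$, and all of whose discs meet every $Z_i$. Its limit set is therefore contained in $Z_1\cap\dots\cap Z_p$.

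For $N\in\cN$, let $Z^N$ be a tuple with independent components, the $i$-th one being the union of $N_i$ independent sets of law $\mu_R$. Put
$$g_k=\min_{N\in\cN}\P\big(Z^N\text{ is }(k,N)\text{-good}\big).$$
We have $g_0=1$, and we show by induction that $g_k\geq1/4$ for all $k$.

Fix $N\in\cN$ and realize $Z^N$ with independent standard excursions, $N_i$ of which have colour $i$. Consider their visits to the points of $Y$, with $r=\lambda$ in Definition \ref{visits}. Let $S^y_i$ be the total number of successful visits to $y$ by the excursions of colour $i$, and put
\begin{equation}\label{newlabel}
N^y=\big(\min(S^y_i,2m^2)\big)_{1\leq i\leq p}.
\end{equation}
These vectors are functions of the skeletons. When $N^y\in\cN$, form a tuple by taking, for each $i$, the union of the first $N^y_i$ pieces of colour $i$ at $y$. Let $G_y$ be the event that this tuple is $(k,N^y)$-good. On $G_y$, the larger tuple $\lambda^{-1}(Z^N-y)$ is $(k,N^y)$-good as well.

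Given the skeletons, the events $G_y$ are independent, by Proposition \ref{BM}(3). By Lemma \ref{regen} below and the induction hypothesis, each has conditional probability at least
$$\Big(1-\frac{C\ln R}{R}\Big)^{2pm^2}g_k\geq\frac{g_k}2\geq\frac18,$$
because $R=m^3$. On the event of Lemma \ref{step} below, $Z^N$ is $(k+1,N)$-good as soon as each of the sets $Y_b'$ of that lemma contains a point $y$ for which $G_y$ holds. Hence
$$g_{k+1}\geq\frac13-4L^2\Big(\frac78\Big)^{n^{3/2}}\geq\frac14$$
for $n$ large, independently of $k$. This completes the induction. It follows that $Z^N$ is $N$-good with probability at least $1/4$.

We now turn to $B$. Stop it on $\partial D(0,4R)$ and consider its visits to the single point $y=2R$, with $r=1$. With positive probability, at least $2pm^2$ of them are successful. In that case, split the first $2pm^2$ pieces into $p$ consecutive groups of equal size, and take the union of each group. By Proposition \ref{BM}(3) and Lemma \ref{regen}, the resulting tuple is $(2m^2,\dots,2m^2)$-good with conditional probability at least $1/8$. Let $E_0$ be the event that all this happens, so that $\P(E_0)>0$. The $p$ groups occupy disjoint time intervals. Thus, on $E_0$, there is an $n$-tree with root radius $1$ whose limit set consists of points visited at least $p$ times by the stopped path. This path has diameter at least $4R$.

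Let $E_j$ be the same event for the motion $2^jB(4^{-j}\cdot)$. It is determined by $B$ up to the hitting time of $\partial D(0,2^{2-j}R)$, and these times decrease to $0$. Since $\P(\limsup_jE_j)\geq\P(E_0)>0$, Blumenthal's zero-one law shows that almost surely infinitely many $E_j$ occur. The proposition follows.\qed

\vspace{2mm}
The next lemma is the single scale estimate. We keep the notation introduced around \eqref{newlabel}.

\begin{lemma}\label{step}
Let $n$ be large and $N\in\cN$. With probability at least $1/3$, there are a nonempty set $\cB'\subset\cB$ and sets $Y'_b\subset Y_b$, $b\in\cB'$, each with at least $n^{3/2}$ elements, such that $(y_b,N^{y_b})_{b\in\cB'}$ is a pattern for $N$ for every choice of points $y_b\in Y'_b$. The event and the sets are functions of the skeletons.
\end{lemma}

\noindent{\bf Proof.} All the estimates below are uniform in $N$. Put
$$\theta_i=\partial_iV(N)=\frac{2n^2}{m^3}(2m^2-N_i)\in\Big[0,\frac{2n^2}{m}\Big],$$
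$$a_y=\sum_{i=1}^p\theta_i(S^y_i-N_i),\qquad h_b=n^{-6}\sum_{y\in Y_b}a_y.$$
For an excursion $\omega$, let $J_y(\omega)$ be its number of successful visits to $y$, and let $\bar J_b(\omega)$ be the average of $J_y(\omega)$ over $y\in Y_b$. Then $h=\sum_\omega\xi^\omega$, where $\xi^\omega_b=\theta_i(\bar J_b(\omega)-1)$ if $\omega$ has colour $i$. The vectors $\xi^\omega$ are independent. By Lemma \ref{counts} below, they are centred and
\begin{equation}\label{third}
\sum_\omega\E\big[\|\xi^\omega\|_\infty^3\big]\leq2pm^2\Big(\frac{2n^2}m\Big)^3Cn^6\leq\frac Cn.
\end{equation}

Let $\Omega_0$ be the event that $|S^y_i-N_i|\leq n^2m$ for all $y\in Y$ and $i\leq p$. Each $S^y_i-N_i$ is a sum of at most $2m^2$ independent centred variables, whose subexponential norms are at most $Cn$ by Lemma \ref{counts}. Bernstein's inequality gives
$$\P(|S^y_i-N_i|>t)\leq2\exp\Big(-c\min\Big(\frac{t^2}{m^2n^2},\frac tn\Big)\Big).$$
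With $t=n^2m$ and \eqref{sizes}, we get $\P(\Omega_0^c)\leq2p\,e^{2n-cn^2}=o(1)$.

On $\Omega_0$, both $|a_y|$ and $|h_b|$ are at most $2pn^4$. Define
$$Y'_b=\{y\in Y_b;\ a_y\geq h_b-1\}$$
and let $\phi=\#Y'_b/n^6$. The average of $a_y-h_b$ over $Y_b$ vanishes, so $0\leq4pn^4\phi-(1-\phi)$. Therefore
$$\#Y'_b\geq\frac{n^6}{4pn^4+1}\geq n^{3/2}.$$
The derivative of $t\mapsto(2m^2-t)_+^2$ is $2$-Lipschitz. Hence, on $\Omega_0$,
$$V(N^y)=V(S^y)\geq V(N)+a_y-\frac{n^2}{m^3}\,p\,(n^2m)^2\geq V(N)+a_y-1,$$
and so
\begin{equation}\label{gain}
V(N^y)-V(N)\geq h_b-2\qquad\text{for all }y\in Y'_b.
\end{equation}

\emph{First case: $V(N)\geq-n^2m/2$.} We take $\cB'=\cB$. On $\Omega_0$, \eqref{gain} gives $V(N^y)\geq-n^2m/2-2pn^4-2\geq-n^2m$ for $y\in Y'_b$, so $N^y$ is a label. If moreover $F(h)\geq-1$, then \eqref{gain} and Proposition \ref{net}(1) show that every choice of the $y_b$ gives a pattern. It is thus enough to prove that $\P(F(h)\geq-1)\geq1/2-o(1)$.

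Fix a smooth function $\chi:\R\to[0,1]$ that vanishes on $]-\infty,-1]$ and satisfies $\chi(t)+\chi(-t)=1$. Put $G=\chi\circ F$. By Lemma \ref{smooth} below, $\nabla G$ is bounded, and Taylor's formula gives, for all $w,\xi\in\R^\cB$,
$$|G(w+\xi)-G(w-\xi)-2\nabla G(w)\cdot\xi|\leq C\|\xi\|_\infty^3.$$
We pass from $h$ to $-h$ by changing the signs of the $\xi^\omega$ one at a time. At each step the linear term has mean zero, since $\xi^\omega$ is centred and independent of the other vectors. By \eqref{third},
$$|\E[G(h)]-\E[G(-h)]|\leq C/n.$$
On the other hand, Proposition \ref{net}(2) gives $G(-h)=1-G(h^\perp)$. The quarter turn preserves the law of a standard excursion and maps $Y_b$ onto $Y_{b^\perp}$, so $h^\perp$ has the law of $h$. Thus $\E[G(-h)]=1-\E[G(h)]$, and
$$\P(F(h)\geq-1)\geq\E[G(h)]\geq\frac12-\frac Cn.$$

\emph{Second case: $V(N)<-n^2m/2$.} We fix a bond $b$ and take $\cB'=\{b\}$. Here $\sum_i(2m^2-N_i)^2>m^4/2$, that is, $\sum_i\theta_i^2>2n^4/m^2$. By Lemma \ref{counts},
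$$\Var(h_b)=\sum_iN_i\theta_i^2\Var(\bar J_b)\geq n^4.$$
The Berry--Esseen theorem and \eqref{third} then give $\P(h_b\geq n^{3/2}+2)=1/2-o(1)$. On the intersection of this event with $\Omega_0$, \eqref{gain} shows that $V(N^y)\geq V(N)+n^{3/2}$ for all $y\in Y'_b$. So $N^y$ is a label and $(y,N^y)$ is a pattern.\qed

\begin{lemma}\label{counts}
For a standard excursion and $n$ large, we have, for all $y\in Y$, $b\in\cB$ and integers $k\geq0$,
$$\E[J_y]=1,\qquad\P(J_y>k)\leq e^{-k/n},\qquad\E\big[\max_{y\in Y}J_y^3\big]\leq Cn^6,\qquad\Var(\bar J_b)\geq\tfrac12.$$
\end{lemma}

\noindent{\bf Proof.} By Proposition \ref{BM}(2), the excursion spends a mean time $\lambda^2\ln R$ in $D(y,\lambda)$, all of it during successful visits to $y$. By scaling and rotation invariance, a Brownian motion started anywhere on $\partial D(y,\lambda)$ and stopped on $\partial D(y,R\lambda)$ also spends a mean time $\lambda^2\ln R$ in $D(y,\lambda)$. The strong Markov property, applied when each successful visit first hits $D(y,\lambda)$, gives $\E[J_y]=1$.

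At the end of a visit to $y$, the path is at distance $R\lambda$ from $y$. If it were not stopped, it would then reach distance $2R$ before distance $\lambda$ with probability $\ln R/\ln(2R/\lambda)$, which is at least $1/n$ by \eqref{sizes}. On that event the excursion ends without another successful visit to $y$. Hence $\P(J_y>k)\leq(1-1/n)^k$. It follows that $\P(\max_yJ_y>k)\leq\min(1,e^{2n-k/n})$, which gives the third estimate.

Finally, the excursion starts at distance at least $1/2$ from $b$, and the cell of $b$ lies in $D(b,\delta)$. By Proposition \ref{BM}(1),
$$\Var(\bar J_b)=\E[(\bar J_b-1)^2]\geq\P(\bar J_b=0)\geq\frac{\ln(1/(2\delta))}{\ln(2R/\delta)},$$
and the last ratio tends to $1$.\qed

\begin{lemma}\label{smooth}
There is an absolute constant $C$ such that, for all $L$, all $h,\xi\in\R^\cB$ and $j=1,2,3$,
$$\Big|\frac{d^j}{dt^j}F(h+t\xi)\Big|\leq C\|\xi\|_\infty^j.$$
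\end{lemma}

\noindent{\bf Proof.} We may assume $\|\xi\|_\infty=1$ and take the derivatives at $t=0$. Equip $\R^\cB$ with the scalar product $\langle g,g'\rangle=\sum_be^{h_b}g_bg'_b$. The gradient of a function $f$ on the vertices is the vector $(f(b^+)-f(b^-))_b$. Let $\Pi$ be the orthogonal projection on the space $\mathcal G$ of gradients of functions that vanish on both sides. Let $g$ be the gradient of the minimizer in the definition of $F(h)$, so that $\Pi g=0$ and $\langle g,g\rangle=e^{F(h)}$. Denote by $T_t$ the multiplication by $(e^{t\xi_b}-1)_b$. For small real $t$,
\begin{align*}
e^{F(h+t\xi)}&=\min_{g'\in\mathcal G}\langle g+g',(I+T_t)(g+g')\rangle\\
&=\langle g,g\rangle+\langle g,T_tg\rangle-\langle g,T_t\Pi(I+\Pi T_t\Pi)^{-1}\Pi T_tg\rangle.
\end{align*}
For complex $t$ with $|t|\leq1/5$, we have $\|T_t\|\leq e^{1/5}-1<1/4$. The last expression therefore extends analytically to this disc, where its ratio to $\langle g,g\rangle$ differs from $1$ by at most $\frac14+\frac1{16}\cdot\frac43=\frac13$. So $F(h+t\xi)-F(h)$ extends to an analytic function bounded by $1$ on this disc, and Cauchy's estimates give the result.\qed

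\begin{lemma}\label{regen}
Let $W$ be a Brownian motion started at any point of $\partial D(0,R/2)$ and stopped on $\partial D(0,R)$. Let $H$ be the event that it hits $\D$, and let $Z$ be the intersection of its range with $\D$. For $R$ large, the conditional law of $Z$, given $H$ and the end point of $W$, is almost surely bounded below, as a measure, by $(1-CR^{-1}\ln R)\,\mu_R$.
\end{lemma}

\noindent{\bf Proof.} Put $\ell=\ln R$. By Proposition \ref{BM}(4), we may replace $W$ by $e^{U+i\Theta}$, where $U_0=\ell-\ln2$, stopped at the time $\tau$ when $U$ hits $\ell$. Then $H$ is the event that $U$ vanishes before $\tau$, and $\P(H)=(\ln2)/\ell$. On $H$, let $\sigma$ and $\sigma'$ be the first and last zeros of $U$ before $\tau$. By the strong Markov property and Proposition \ref{BM}(5), the three parts of $U$ delimited by $\sigma$ and $\sigma'$ are independent given $H$. Moreover,
\begin{equation}\label{times}
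\E[e^{-\sigma/2}\mid H]\leq\frac{e^{-(\ell-\ln2)}}{\P(H)}\leq\frac{C\ell}R,\qquad
\E[e^{-(\tau-\sigma')/2}\mid H]=\frac\ell{\sinh\ell}\leq\frac{C\ell}R.
\end{equation}
We have $Z=e^{i\Theta_\sigma}Z_0$, where $Z_0$ is a function of the middle part of $(U,\Theta-\Theta_\sigma)$. Given $H$, the variables $\sigma$, $Z_0$ and $\tau-\sigma'$ are independent, and an independent uniform rotation of $Z_0$ has law $\mu_R$.

A centred Gaussian variable of variance $t$, taken modulo $2\pi$, has density
$$1+2\sum_{k\geq1}e^{-k^2t/2}\cos(kx)\geq\kappa(t):=(1-4e^{-t/2})_+$$
with respect to the uniform law. Hence, given $U$ and the increments of $\Theta$ on $[\sigma,\sigma']$, the pair $(\Theta_\sigma,\Theta_\tau)$ modulo $2\pi$ has density at least $\kappa(\sigma)\kappa(\tau-\sigma')$ with respect to the uniform law on the torus. We take expectations and use \eqref{times}. Given $H$, the joint law of $Z$ and of the end point is then at least $(1-C\ell/R)\,\mu_R\otimes\upsilon$, where $\upsilon$ is the uniform law on $\partial D(0,R)$.

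Finally, by the strong Markov property at $\sigma$ and the Poisson formula, the law of the end point given $H$ has density at most $(R+1)/(R-1)$ with respect to $\upsilon$. Dividing by this density proves the lemma.\qed

\section{Proof of Theorems \ref{mult} and \ref{GFF}}

The upper bounds hold for every planar set, so only the lower bounds need a proof.

\vspace{2mm}
\emph{Proof of}: ${\rm dim}_C(M_p(I))\geq2$.

Work on the event of Theorem \ref{main}. The set $M_p(I')$ is nonempty for every subinterval $I'$ of $I$, so $M_p(I)$ is dense in $B(I)$. A quasisymmetric embedding between metric spaces extends to a quasisymmetric embedding between their completions (\cite{TV}, or \cite[Chapter 10]{He}). Every quasisymmetric metric on $M_p(I)$ is therefore the restriction of a quasisymmetric metric on $B(I)$, and Theorem \ref{main} applies.\qed

\vspace{2mm}
\emph{Proof of}: ${\rm dim}_C(\mathbb A_{-a})\geq2$.

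We use the following result of Aru, Lupu and Sep\'ulveda \cite{ALS}. In the unit disc, take a critical Brownian loop soup and an independent Poisson process of boundary to boundary Brownian excursions, whose intensity is a suitable positive multiple of the excursion measure, proportional to $a^2$. Then $\mathbb A_{-a}$ has the law of the closed union of the clusters that contain an excursion.

We may thus assume that $\mathbb A_{-a}$ contains the ranges of all these excursions. The excursion measure is infinite, so almost surely one of them hits $\partial D(0,1-1/j)$ for some integer $j\geq2$. For each $j$, finitely many excursions hit this circle, and after doing so they evolve as Brownian motions stopped on $\partial\D$. By Theorem \ref{main}, the range of each of them has conformal dimension $2$. The conclusion follows because ${\rm dim}_C$ is monotone under inclusion.\qed

\end{document}
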